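\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\sH}{\mathsf H}\newcommand{\sI}{\mathsf 1}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
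\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\|#1\|_{\rm av}}

\title{\bf Homogenization of disordered Weyl semimetals:\\ stability against rare regions in class C}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\maketitle

\begin{abstract}\noindent
In three dimensions, the transition between a trivial insulator and a stack of Chern insulators passes through a Weyl semimetal. Effective medium theory predicts that the semimetal survives weak disorder, while rare-region arguments predict that it does not. We prove that it survives, on all length scales, for two-band lattice Hamiltonians with the particle-hole symmetry of spin-singlet superconductors (class C) and with independent on-site disorder of small but fixed strength. The Weyl nodes persist, at positions given to leading order by the Born formula, and carry exact random Bloch waves of zero energy. The number of states per site in $[-\eta,\eta]$ lies between $c\eta^3$ and $C\eta^{3-2\kappa}$, where $\kappa$ may be taken arbitrarily small at weak disorder. Wave packets at the nodes obey a deterministic Weyl equation in the large-scale limit, and move ballistically. The Hall conductivity is well defined, depends continuously on the parameters, and is not quantized. The topological transition is thus a delocalized phase of positive width. The proof is a multiscale homogenization argument in which rare resonances are collected in a sparse defect set, whose density is controlled by the repulsion of levels from zero energy.
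\end{abstract}

\noindent\textbf{Keywords:} Weyl semimetal; topological Anderson transition; stochastic homogenization; rare regions; correctors; ballistic transport; weak Chern number.

\medskip\noindent\textbf{MSC codes:} 35B27, 35Q41, 47B80, 82B44.

\section{Introduction}\label{sec:intro}

This paper studies a topological phase transition in a three-dimensional random medium. Insulators with different invariants can be connected only by closing the gap. For a clean Chern insulator in the plane, this typically happens at one value of a parameter. For a stack of coupled Chern layers, the gap stays closed on a whole interval. There, the bands touch conically at isolated momenta, the \emph{Weyl nodes}, and the Hall conductivity moves continuously from one plateau to the next \cite{BB11}. Disorder displaces the phase boundaries. This produces the topological Anderson insulator \cite{LCJS09,GWATB09} and its three-dimensional relatives \cite{Chen15,LOS16}.

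Such effects are usually computed by replacing the random medium with an effective homogeneous one. Bal \cite{Bal26} justified this for rapidly oscillating fluctuations, and identified rare regions as the main obstacle: they fill the gap of the effective operator with spectrum. In two dimensions, he recovered the effective index by computing it along cuts that avoid these regions. His argument relies on the gap of the effective operator, and so it stops short of the transition. In a semimetal there is no gap, the Green's function decays only like a power, and rare regions cannot be isolated from their surroundings.

Whether the effective medium picture is correct for a Weyl semimetal has long been debated. Weak disorder is irrelevant by power counting, which suggests that the density of states keeps vanishing at the nodal energy \cite{Fradkin86,GC11}. On the other hand, a rare region can bind a state at that energy, and such states were predicted to destroy the semimetal at any disorder strength \cite{NHS14}. This was contested in \cite{BDA18}, but is supported by numerical simulations \cite{PHD16} and by the recent analysis \cite{Wilson26}. Simulations in the particle-hole symmetric classes D and BDI led to the same conclusion \cite{WPGD17,PW21}.

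We show that the answer is different in the symmetry class C of \cite{AZ97}, which describes quasiparticles in spin-singlet superconductors. For an open set of clean Hamiltonians in this class, and for independent disorder of any sufficiently small strength, the semimetal is stable on all scales. The disorder strength is \emph{fixed}, and no separation of scales is assumed. We construct exact zero-energy Bloch waves, determine the exponent of the density of states up to an arbitrarily small loss, prove homogenization of the dynamics to the Weyl equation, and show that the Hall conductivity interpolates continuously between plateaus. To our knowledge, the stability of a Weyl semimetal had not been proved for any lattice model with independent disorder.

Rare regions do occur in our model. The point is that in class C three real parameters must be tuned to bind a state at zero energy, whereas one suffices for a scalar potential. A site therefore scatters with strength $T$ with probability $O(T^{-3})$, and the scattering strength has a finite second moment. This is what a stationary corrector requires. The difficulty is to exclude that resonances at different places hybridize into a metallic band, since their density at a given energy is allowed to be as large as that of the Weyl states. We propagate two statements from scale to scale. The first says that a filtered plane wave is a very good approximate zero mode. The second says that every low-energy state either resembles a modulated plane wave or puts weight on a sparse defect set. Each is used to improve the other.

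\medskip\noindent{\bf Related work and outline.} The closest rigorous results on disordered semimetals concern a hierarchical supersymmetric model \cite{AFP20} and quasiperiodic potentials \cite{Mastro20}, which have no rare regions. In two dimensions, a jump of the Chern number forces delocalization at some value of the energy or of a parameter \cite{GKS07,PRR26}, but this does not describe the dynamics there. Absolutely continuous spectrum for the weakly disordered scalar Anderson model in dimensions $d\ge3$ is the subject of the recent preprint \cite{OAI26}. It concerns energies inside the band, and we do not use it. The quadratic vanishing of the density of states caused by level repulsion in class C is familiar in physics \cite{AZ97,SF99}.

Several of our tools have well-known ancestors. Stationary correctors go back to \cite{Kozlov79,PV81}, and the fibration of a random Schr\"odinger operator over the probability space is developed in \cite{DS21}. Large-scale regularity is central in \cite{AL87,AKM19}, where the operators are coercive. Inductions over scales with sparse bad regions appear in \cite{FS83,BK91,SZ06}. Our single-site estimates are in the spirit of the decoupling bounds of \cite{AM93}. That a vanishing density of states gives regularity of the Fermi projection is shown in \cite{SBS22}, where the vanishing is a hypothesis.

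Section~\ref{sec:setting} states the results, and section~\ref{sec:appl} applies them to a layered Chern insulator. Section~\ref{sec:prelim} contains preliminary estimates. The induction is carried out in sections~\ref{sec:poincare} and~\ref{sec:close}, and the theorems are deduced in section~\ref{sec:proofs}. Concentration estimates are proved in appendix~\ref{app}.

\section{Setting and main results}\label{sec:setting}

\paragraph{Notation.} Let $\T^3=\R^3/(2\pi\Z)^3$, and let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices. We write $|\cdot|$ for the Hilbert--Schmidt norm of a matrix, $\|\cdot\|$ for Hilbert space and operator norms, $\one_U$ for an indicator function, and $B(x,\rho)$ for a lattice ball. The relation $X\lesssim Y$ means $X\le CY$, with $C$ independent of the disorder strength and of the length scale.

\medskip\noindent\textbf{(i) Operators and disorder.} On $\ell^2(\Z^3;\C^2)$ we consider
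\begin{equation}\label{eq:H}
H=H_0+\lambda V,\qquad (H_0u)(x)=\sum_eT_e\,u(x+e),\qquad \sum_eT_e\,e^{ik\cdot e}=d(k)\cdot\sigma,\qquad V(x)=v_x\cdot\sigma ,
\end{equation}
under the following assumptions.
\begin{enumerate}[label=\textup{[H\arabic*]},leftmargin=*,nosep]
\item \emph{Weyl nodes}: $d:\T^3\to\R^3$ is an even trigonometric polynomial. Its zero set $\{k^0_1,\dots,k^0_N\}$ is not empty, and $\nabla d$ is invertible at each zero.
\item \emph{Disorder}: the vectors $v_x\in\R^3$ are i.i.d.\ and centered, satisfy $|v_x|\le1$, and have a bounded density.
\end{enumerate}
Condition [H1] is open among even polynomials of a given degree. Since $d$ is even, $T_e=T_{-e}$ is a real combination of Pauli matrices, and
\begin{equation}\label{eq:PHS}
\sigma_2\overline H\sigma_2=-H
\end{equation}
for every configuration. This is the symmetry of class C. For a superconductor, the third component of $v_x$ is a random potential and the first two are a random pairing amplitude.

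Let $\omega=(v_x)$ and $(\tau_x\omega)_y=v_{x+y}$. A \emph{wave} with momentum $k$ and amplitude $F\in L^2(\PP)$ is the random field $u(x)=e^{ik\cdot x}F(\tau_x\omega)$. The operator $H$ maps waves to waves. It acts on their amplitudes as the bounded self-adjoint operator
\[
\sH(k)F=\sum_eT_e\,e^{ik\cdot e}\,F\circ\tau_e+\lambda V(0)F\qquad\text{on }L^2(\PP;\C^2).
\]
Matrix-valued amplitudes are treated column by column. We write $\ip F{F'}=\EE F^*F'$, and $\sI$ for the constant amplitude equal to the identity matrix $I$. The trace per site is $\cT(B)=\EE\tr B(0,0)$, and the density of states measure is $\cN(\cdot)=\cT(\one_{(\cdot)}(H))$.

\medskip\noindent\textbf{(ii) Stability of the nodes.} The Born correction of \eqref{eq:H} is $\lambda^2M$, where
\[
M=-\EE\bigl[V(0)\,g_0\,V(0)\bigr],\qquad g_0=\int_{\T^3}(d(k)\cdot\sigma)^{-1}\frac{dk}{(2\pi)^3}.
\]
\begin{theorem}[Stability of the Weyl semimetal]\label{thm:main}
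Assume \textup{[H1]--[H2]}, and let $0<\kappa\le10^{-3}$. There are $\lambda_0,c,C>0$ such that the following holds for $0<\lambda\le\lambda_0$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,nosep]
\item For each $a\le N$ there are $k_a\in\T^3$ and $\Omega_a\in L^2(\PP;\C^{2\times2})$, with $\EE\,\Omega_a^*\Omega_a=I$, such that almost surely
\[
H\Psi_a^\infty=0,\qquad \Psi_a^\infty(x):=e^{ik_a\cdot x}\,\Omega_a(\tau_x\omega).
\]
The two columns of $\Omega_a$ span $\ker\sH(k_a)$.
\item As $\lambda\to0$, we have $\Omega_a\to\sI$ in $L^2(\PP)$, $k_a\to k^0_a$, and $d(k_a)\cdot\sigma+\lambda^2M=o(\lambda^2)$.
\item For all $0<\eta\le1$,
\[
c\,\eta^3\le\cN([-\eta,\eta])\le C\,\eta^{3-2\kappa}.
\]
\end{enumerate}
The constants $\lambda_0,c,C$ can be chosen uniformly for $d$ in any compact set $\mathcal D$ of polynomials of bounded degree satisfying \textup{[H1]}.
\end{theorem}
\noindent By the ergodic theorem, $|\Psi^\infty_a|^2$ has spatial average $2$, so that these zero modes are extended. No parameter of $H$ is tuned.

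\medskip\noindent\textbf{(iii) Homogenized dynamics.} The effective Weyl operator at the node $k_a$ has symbol
\[
D_a(q)=\ip{\Omega_a}{q\cdot\nabla\sH(k_a)\,\Omega_a},\qquad q\in\R^3,
\]
and acts on $L^2(\R^3;\C^2)$. For $\phi:\R^3\to\C^2$, define the wave packet $(I_\eps\phi)(x)=\eps^{3/2}\Psi^\infty_a(x)\phi(\eps x)$.
\begin{theorem}[Homogenization at fixed disorder]\label{thm:hom}
In the setting of Theorem~\ref{thm:main}, $D_a(q)=(J_aq)\cdot\sigma$ for a real matrix $J_a$, which tends to $\nabla d(k^0_a)$ as $\lambda\to0$. For fixed $\lambda\le\lambda_0$, every Schwartz function $\phi$ and every $t\in\R$,
\begin{equation}\label{eq:dyn}
\lim_{\eps\to0}\ \EE\,\bigl\|e^{-itH/\eps}I_\eps\phi-I_\eps e^{-itD_a}\phi\bigr\|^2=0 .
\end{equation}
Moreover, there is $Z_a\in[\frac12,1]$ such that, for $q\in\R^3$ and $z\notin\R$,
\begin{equation}\label{eq:pole}
\lim_{\eps\to0}\ \eps\sum_{x\in\Z^3}\EE\,(H-\eps z)^{-1}(0,x)\,e^{i(k_a+\eps q)\cdot x}=Z_a\,(D_a(q)-z)^{-1}.
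\end{equation}
\end{theorem}
\noindent Thus the averaged Green's function keeps an undamped Weyl pole at each node.
\begin{corollary}[Ballistic transport]\label{cor:ball}
There is $c>0$ such that, for $\lambda$ small, for every continuous $\chi:\R\to[0,1]$ with $\chi(0)=1$, and for all large $t$,
\[
\EE\sum_{|x|\ge ct}\bigl|\bigl(\chi(H)e^{-itH}\bigr)(x,0)\bigr|^2\ge c\,t^{-3}.
\]
\end{corollary}
\noindent The moment of order $p$ of the position is therefore at least of order $t^{p-3}$, and dynamical localization fails in every neighborhood of zero energy.

\medskip\noindent\textbf{(iv) Hall conductivity.} Let $P=\one_{(-\infty,0)}(H)$ be the Fermi projection, and $\partial_jB=-i[X_j,B]$, with $X_j$ the position operators. The Hall conductivity per layer, in natural units, is the weak Chern number \cite{BES94,PSB16}
\[
\Ch_{ij}=2\pi i\,\cT\bigl(P[\partial_iP,\partial_jP]\bigr).
\]
For superconductors, it gives the spin Hall conductivity. It is an integer when $H$ has a gap at $0$.
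\begin{theorem}[Continuity of the Hall conductivity]\label{thm:hall}
Let $\mathcal D$ and $\lambda_0$ be as in Theorem~\ref{thm:main}. For $(d,\lambda)\in\mathcal D\times[0,\lambda_0]$ we have $\cT(|\partial_jP|^2)<\infty$, and $\Ch_{ij}$ is a continuous function on $\mathcal D\times[0,\lambda_0]$.
\end{theorem}

\begin{remark}[Scope]
The symmetry \eqref{eq:PHS} is essential: a scalar random potential, which breaks it, is expected to destroy the semimetal. The theorems describe the Fermi level and its scaling neighborhood. They do not determine the spectral type at nonzero energies. We expect that $\kappa$ can be removed from Theorem~\ref{thm:main}(iii), but we do not prove this.
\end{remark}

\section{Application to a layered Chern insulator}\label{sec:appl}

Consider the family
\[
d_m(k)=\bigl(1+\cos k_1-\cos k_2,\ \ \sin k_1\sin k_2,\ \ m-\cos k_1-\cos k_2-\tfrac12\cos k_3\bigr),\qquad m>-\tfrac12 .
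\]
At fixed $k_3$, the first two components vanish at $(\pm\frac\pi2,0)$, with negative Jacobian, and at $(\pi,\pm\frac\pi2)$, with positive Jacobian. The third component equals $m-1-\frac12\cos k_3$ at the first pair of points, and is positive at the second pair. The Chern number of the slice is the degree of $d_m/|d_m|$, which is $1-\sgn(m-1-\frac12\cos k_3)$. The clean system is therefore an insulator with $\Ch_{12}=2$ for $|m|<\frac12$, and with $\Ch_{12}=0$ for $m>\frac32$. Both gaps persist under weak disorder. For $\frac12<m<\frac32$, condition [H1] holds with the four nodes $(\pm\frac\pi2,0,\pm\arccos(2m-2))$, and averaging over $k_3$ gives $\Ch_{12}=\frac2\pi\arccos(2m-2)$.

\begin{corollary}[The transition is a phase]\label{cor:layer}
Let $\mathcal I\subset(\frac12,\frac32)$ be a compact interval. For $\lambda$ small, Theorems~\ref{thm:main} and~\ref{thm:hom} and Corollary~\ref{cor:ball} hold for every $m\in\mathcal I$. The Hall conductivity $\Ch_{12}$ is continuous in $m\in\mathcal I$, and converges uniformly to $\frac2\pi\arccos(2m-2)$ as $\lambda\to0$.
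\end{corollary}
\begin{proof}
Take $\mathcal D=\{d_m:m\in\mathcal I\}$, and apply Theorem~\ref{thm:hall}.
\end{proof}
\noindent At fixed weak disorder, the two plateaus are thus separated by an interval of parameters on which the Fermi level is delocalized, and the Hall conductivity takes every value in an interval.

\section{Filters, waves and single-site estimates}\label{sec:prelim}

An operator has \emph{range} $\rho$ if its kernel vanishes for $|x-y|>\rho$. A random field has \emph{dependence range} $\rho$ if its value at $x$ is determined by the $v_y$ with $|y-x|\le\rho$.

\paragraph{Polynomial filters.} Let $h=4+\sum_e\|T_e\|$, which bounds $\|H\|$ and $\|\sH(k)\|$ for $\lambda\le1$. For $L\ge1$, let $j$ be the largest odd integer not exceeding $L$, and define $f_L$ by
\[
f_L(h\sin\varphi)=\Bigl(\frac{\sin j\varphi}{j\sin\varphi}\Bigr)^8 .
\]
This is an even polynomial of degree at most $8L$. For $|E|\le h$ and $\eta\in\R$,
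\begin{equation}\label{eq:f}
0\le f_L(E)\le1,\qquad f_L(E)\lesssim(1+L|E|)^{-8},\qquad1-f_L(E)\lesssim L^2E^2,\qquad f_L(i\eta)\ge1 .
\end{equation}
In particular $f_L(H)$ has range $O(L)$. The map $k\mapsto f_L(\sH(k))$ is a trigonometric polynomial of degree $O(L)$ and norm at most $1$. By Bernstein's inequality, its Lipschitz constant is $O(L)$.

We smooth in space with $S_L=f_L(\sqrt{-\Delta})$, where $\Delta$ is the lattice Laplacian. This is a scalar Fourier multiplier of range $O(L)$. Its symbol is $O(L)$-Lipschitz and satisfies the first three bounds of \eqref{eq:f} with $|q|$ in place of $E$. Let $\nabla_e\phi=\phi(\cdot+e)-\phi$, for $e$ a hopping vector of $H_0$. The kernels of $S_L$ and $LS_L\nabla_e$ are $O(L^{-3})$. By the Cauchy--Schwarz inequality, multiplication by a matrix field $\xi$ therefore satisfies
\begin{equation}\label{eq:avg}
\|\xi S_L\|^2+L^2\|\xi S_L\nabla_e\|^2\lesssim\sup_x\ L^{-3}\sum_{y\in B(x,CL)}|\xi(y)|^2 .
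\end{equation}

\paragraph{Waves.} For a wave, or a finite vector of waves with possibly different momenta, we set $\av u^2=\EE|u(0)|^2$ and $\ip uw=\EE\,u(0)^*w(0)$. We use the following \emph{averaging principle}. Let $B_0,\dots,B_m$ be uniformly bounded random operators of finite range that map waves to vectors of waves. If $\|B_0u\|\le\sum_{i\ge1}\|B_iu\|$ almost surely for all $u\in\ell^2$, then $\av{B_0u}\le\sum_{i\ge1}\av{B_iu}$ for all waves $u$. To see this, restrict $u$ to a large cube, take $L^2(\PP)$ norms, and divide by the square root of the volume. A wave has a translation-invariant covariance. By Bochner's theorem it has a spectral measure on $\T^3$, and bounded Fourier multipliers act on it.

\begin{lemma}[Parity]\label{lem:parity}
Let $g$ be a bounded real Borel function. The Hermitian matrix $\ip\sI{g(\sH(k))\sI}$ is a multiple of $I$ if $g$ is even, and is traceless if $g$ is odd.
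\end{lemma}
\begin{proof}
Let $\check\omega=(v_{-x})_x$. The antiunitary map $\mathcal CF(\omega)=\sigma_2\overline{F(\check\omega)}$ anticommutes with $\sH(k)$ for every $k$, because $T_{-e}=T_e$ and $\sigma_2\overline{\sigma_j}\sigma_2=-\sigma_j$. The matrix $B$ in the statement thus satisfies $\sigma_2\overline B\sigma_2=\pm B$, with the sign given by the parity of $g$.
\end{proof}

Let $\nu_k$ be the spectral measure of $\sI$, that is, $\int g\,d\nu_k=\tr\ip\sI{g(\sH(k))\sI}$. Then $\cN=\int\nu_k\,dk/(2\pi)^3$. We measure how close a filtered plane wave is to a zero mode by
\begin{equation}\label{eq:E}
\cE(k,\eta)=\int E^2\psi_\eta(E)\,d\nu_k(E),\qquad\psi_\eta(E)=\prod_{m=1}^4\Bigl(1+\frac{E^2}{m^2\eta^2}\Bigr)^{-1}\asymp\Bigl(1+\frac{|E|}\eta\Bigr)^{-8}.
\end{equation}
This quantity is nondecreasing in $\eta$, and
\begin{equation}\label{eq:ELip}
\|\sH(k)f_L(\sH(k))\sI\|^2\lesssim\cE(k,1/L),\qquad\cE(k,\eta)^{1/2}\lesssim\cE(k',\eta)^{1/2}+|k-k'| .
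\end{equation}
The first bound follows from \eqref{eq:f}. For the second, $\cE^{1/2}$ is comparable to $\|\sH(1+\sH^2/\eta^2)^{-2}\sI\|$, and the operator appearing here is $O(1)$-Lipschitz in $k$ by the resolvent identity.

\paragraph{Single-site estimates.} Let $G=(H-i\eta)^{-1}$ with $0<|\eta|\le1$, and let $\PP_0$ denote the probability conditioned on $(v_x)_{x\ne0}$. The next lemma is the only place where the density of $v_x$ is used. Its parts (ii) and (iii) hold because the exponent in (i) exceeds $2$.
\begin{lemma}[Resonances]\label{lem:site}
\textup{(i)} For $T>0$, we have $\PP_0(\|G(0,0)\|>T)\lesssim(\lambda T)^{-3}$.

Let now $\cA$ be an event with $\PP_0(\cA)\le\pi_0$ almost surely.

\textup{(ii)} For $B\subset\Z^3$, the sum $Y_B=\sum_{y\in B}|G(0,y)|^2$ satisfies $\EE[Y_B\one_\cA]\lesssim\pi_0^{1/3}\,\EE Y_B$.

\textup{(iii)} Let $u$ be a wave whose amplitude $F$ is bounded and depends on finitely many $v_x$. With $C_F$ independent of $\eta$, $\lambda$ and the momentum,
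\[
|\eta\,Gu(0)|\le C_F|\eta|^{-3},\qquad\EE\bigl[|\eta\,Gu(0)|^2\one_\cA\bigr]\le C_F\,\pi_0^{1/3}.
\]
\end{lemma}
\begin{proof}
(i) By the Schur complement formula, $G(0,0)=(\lambda v_0\cdot\sigma+\Sigma)^{-1}$ with $\Sigma$ independent of $v_0$. By \eqref{eq:PHS}, $\sigma_2\overline G\sigma_2=-G$, and hence $\sigma_2\overline\Sigma\sigma_2=-\Sigma$. This means that $\Sigma=b\cdot\sigma+ib_0$ with $b\in\R^3$ and $b_0\in\R$. Therefore $\|G(0,0)\|=(|\lambda v_0+b|^2+b_0^2)^{-1/2}$, and this exceeds $T$ only for $v_0$ in a ball of radius $(\lambda T)^{-1}$.

(ii) Let $G'$ be the resolvent with $v_0$ replaced by an independent copy $v_0'$. Then
\begin{equation}\label{eq:row}
G(0,y)=\bigl(I-\lambda G(0,0)\,(v_0-v_0')\cdot\sigma\bigr)\,G'(0,y).
\end{equation}
The prefactor has norm at most $X=1+2\lambda\|G(0,0)\|$. By (i), $\PP_0(X>T)\lesssim T^{-3}$, so that $\EE_0[X^2\one_\cA]\lesssim\pi_0^{1/3}$. Since $Y_B\le X^2Y_B'$, where $Y'_B$ does not depend on $v_0$ and has the law of $Y_B$, the claim follows.

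(iii) The first bound follows from the Combes--Thomas estimate $|G(0,y)|\lesssim|\eta|^{-1}e^{-c|\eta||y|}$ \cite{CT73}. Let $u'$ be the wave in the resampled configuration. The difference $u-u'$ is bounded and supported on a fixed finite set, and $\|\eta G'\|\le1$. By \eqref{eq:row}, $|\eta Gu(0)|\le X(|\eta G'u'(0)|+C_F)$. The second factor does not depend on $v_0$, and $\EE|\eta G'u'(0)|^2\le\EE|F|^2$. We conclude as in (ii).
\end{proof}

\section{Correctors and a large-scale Poincar\'e inequality}\label{sec:poincare}

\paragraph{The induction hypotheses.} Set $\alpha=\kappa/1000$ and $p=1000/\kappa$. For $n\in\Z$, let
\[
L_n=\lambda^{-\frac12(1+\alpha)^n},\qquad\hat L_n=L_n\log^2L_n,\qquad\gamma_n=L_n^{-5/4},\qquad K_n=C_2^{\max(n,0)} .
\]
The constants $C_3$, $K$ and $C_2$ below are fixed in this order, and $\lambda$ is taken small afterwards. For any fixed $\beta>0$ we may then assume that $K_n$ and $\log L_n$ are at most $L_n^\beta$ for all $n\ge0$.

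At level $n$ we construct momenta $k_{a,n}$ and a stationary random set $U_n\subset\Z^3$, the \emph{defect set}. Let $\Phi_n(x)$ be the $2\times2N$ matrix with blocks $e^{ik_{a,n}\cdot x}I$. The hypotheses are as follows.
\begin{enumerate}[leftmargin=2.6em,itemsep=2pt]
\item[{[C]}] \emph{Correctors}: $\cE(k_{a,n},1/L_n)\le\gamma_n^2$ and $|k_{a,n}-k_{a,n-1}|\le C_3\gamma_{n-1}$.
\item[{[O]}] \emph{Observability}: almost surely, for all $u\in\ell^2$,
\[
\|u\|\le K\bigl(L_n\|Hu\|+\|S_{L_n}\Phi_n^*u\|\bigr)+K_n\|\one_{U_n}u\| .
\]
\item[{[U]}] \emph{Sparsity}: $U_n$ has dependence range $\hat L_n$, and
\begin{enumerate}[label=(\alph*),nosep]
\item $\PP(0\in U_n)\le L_n^{-3+\kappa}$;
\item $\|\#(U_n\cap B(0,\rho))\|_{L^p(\PP)}\le K_n\rho^{2\kappa}$ for $1\le\rho\le\hat L_n$;
\item there is an event $\cA_n$ with $\PP_0(\cA_n)\le L_n^{-2.9}$ and $\PP(\{0\in U_n\}\setminus\cA_n)\le L_n^{-20}$.
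\end{enumerate}
\end{enumerate}
\begin{proposition}\label{prop:ind}
For $\lambda$ small, \textup{[C]}, \textup{[O]} and \textup{[U]} hold at every level.
\end{proposition}
For $n\le0$ we take $k_{a,n}=k_a^0$ and $U_n=\cA_n=\emptyset$. Then [C] holds because $\cE(k^0_a,\eta)\le2\lambda^2$. By [H1], $L^2|d(k)|^2+\sum_aS_L(k-k_a^0)^2\gtrsim1$ for $L\ge1$. Together with $\lambda L_n\le\lambda^{1/2}$, this gives [O] when $K$ is large enough.

From now on, until the end of section~\ref{sec:close}, we fix $n\ge0$ and assume the hypotheses at all levels $j\le n$.

\begin{lemma}[Density of states]\label{lem:dos}
We have $\cN([-\eta,\eta])\lesssim\eta^{3-2\kappa}$ for $\eta\ge1/L_{n+1}$.
\end{lemma}
\begin{proof}
Let $j\le n$, and let $Q$ be the spectral projection of $H$ on $\{|E|\le(2KL_j)^{-1}\}$. We apply [O] to the columns of $Q(\cdot,0)$, absorb the term containing $H$, square, and take expectations. By cyclicity of $\cT$,
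\[
\cT(Q)\lesssim\cT(\Phi_jS_{L_j}^2\Phi_j^*)+K_j^2\,\PP(0\in U_j)\lesssim L_j^{-3+3\kappa/2}.
\]
Intermediate energies are covered by monotonicity, since $(1+\alpha)(3-2\kappa)\le3-\frac32\kappa$.
\end{proof}

\paragraph{Scales and nodes.} The step from $n$ to $n+1$ uses the scales $\ell_0\ll\ell_1\ll\ell_2\ll\ell\ll\ell_+$ given by
\[
\ell=L_n,\qquad\ell_+=L_{n+1},\qquad\ell_0=\ell^{9/10},\qquad\ell_1=L_{n-4},\qquad\ell_2=(\ell_1\ell)^{1/2},
\]
and the parameters
\[
R=\frac{\ell_+}\ell=\ell^\alpha,\qquad\theta=\frac{\ell_1}{\ell_2}=\frac{\ell_2}\ell\in[R^{-2},R^{-1.9}],\qquad\delta=L_0^{-1/20}.
\]
As $\lambda\to0$, the numbers $R^{-1}$, $\theta$ and $\delta$ tend to $0$ uniformly in $n$.

Let $|k-k_{a,n}|\lesssim\gamma_n$. By [C] and \eqref{eq:ELip}, $\cE(k,1/L_j)\lesssim\gamma_j^2$ for all $j\le n$. Writing $\sH=\sH(k)$, we deduce that
\begin{equation}\label{eq:corr}
\|\sH f_\ell(\sH)\sI\|\lesssim\gamma_n,\qquad\|\sH f_{\ell_0}(\sH)\sI\|\lesssim\ell^{-1.1},\qquad\|f_L(\sH)\sI-\sI\|\lesssim L_0^{-1/5}\quad(L\le\ell).
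\end{equation}
For the second bound, use the level $j$ with $L_j\le\ell_0<L_{j+1}$. For the third, note that $\int E^2d\nu_k=\|\sH\sI\|^2\lesssim\gamma_0^2$, and split the energy axis at the points $\pm1/L_j$:
\begin{equation}\label{eq:mass}
\int\min(1,\ell^2E^2)\,d\nu_k\lesssim L_0^2\gamma_0^2+\sum_{j=0}^nL_{j+1}^2\gamma_j^2\lesssim L_0^{-2/5}.
\end{equation}

\begin{lemma}[Moving the nodes]\label{lem:nodes}
Let $\mu(k)=\ip{f_{\ell_0}(\sH(k))\sI}{\sH(k)f_\ell(\sH(k))\sI}$. If $C_3$ is large enough, there is $k_{a,n+1}$ with $|k_{a,n+1}-k_{a,n}|\le C_3\gamma_n$ and $\mu(k_{a,n+1})=0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:parity}, $\mu(k)=\vec\mu(k)\cdot\sigma$ with $\vec\mu(k)\in\R^3$. By [C] and \eqref{eq:ELip}, $|\vec\mu(k_{a,n})|\le C\gamma_n$, with $C$ independent of $C_3$. Let $k=k_{a,n}+q$ with $|q|\le C_3\gamma_n$, and change the three factors of $\mu$ one at a time. By \eqref{eq:corr} and the Lipschitz bound on the filters, the outer factors contribute $O((\ell_0\gamma_n+\ell\cdot\ell^{-1.1})|q|)$. The middle factor contributes $(d(k)-d(k_{a,n}))\cdot\sigma+O(L_0^{-1/5}|q|)$. Hence
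\[
\vec\mu(k)=\vec\mu(k_{a,n})+\nabla d(k_a^0)\,q+o(1)|q|\qquad\text{as }\lambda\to0 .
\]
The map $q\mapsto q-\nabla d(k_a^0)^{-1}\vec\mu(k)$ thus preserves the ball $\{|q|\le C_3\gamma_n\}$, and Brouwer's theorem applies.
\end{proof}

\paragraph{The two-scale identity.} Let $\Phi=\Phi_{n+1}$, with blocks $\Phi^a$. We define the approximate Bloch waves
\[
\Psi^a=z_a\,f_{\ell_0}(H)\Phi^a,\qquad\Psi=[\Psi^1\ \cdots\ \Psi^N],\qquad\Xi=H\Psi .
\]
The scalar $z_a=1+O(L_0^{-1/5})$ is chosen so that $\ip{\Psi^a}{\Psi^a}=I$, which is possible by Lemma~\ref{lem:parity}. Let $D_e$ be the block diagonal matrix with blocks $\EE[\Psi^a(0)^*T_e\Psi^a(e)]$, and set
\[
\Gamma_e=T_e\Psi(\cdot+e)-\Psi D_e,\qquad D=\sum_eD_e\nabla_e .
\]
The diagonal blocks of $\EE[\Psi^*\Gamma_e]$ vanish. For every $\phi:\Z^3\to\C^{2N}$ we have the exact identity
\begin{equation}\label{eq:twoscale}
H(\Psi\phi)=\Psi D\phi+\Xi\phi+\sum_e\Gamma_e\nabla_e\phi .
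\end{equation}
Since $D_{-e}=D_e^*$, the operator $D$ is self-adjoint. By \eqref{eq:corr}, the $a$-th block of its symbol is $(d(k_{a,n+1}+q)-d(k_{a,n+1}))\cdot\sigma+O(L_0^{-1/5}|q|)$. So there is a constant $q_0>0$ with
\begin{equation}\label{eq:ell}
\|D(q)^{-1}\|\lesssim|q|^{-1}\qquad\text{for }0<|q|\le q_0 .
\end{equation}
The fields $\Psi$, $\Gamma_e$ and $\Xi$ have dependence range $O(\ell_0)$. By \eqref{eq:corr},
\begin{equation}\label{eq:means}
\av{\Psi-\Phi}+\av{\Gamma_e}\lesssim L_0^{-1/5},\qquad\av\Xi\lesssim\ell^{-1.1}.
\end{equation}
The operators $f_{\ell_0}(H)$ and $\ell_0Hf_{\ell_0}(H)$ have norm $O(1)$ and range $O(\ell_0)$. Hence, for \emph{every} configuration and every $x$,
\begin{equation}\label{eq:det}
\sum_{y\in B(x,\ell_0)}\bigl(|\Psi(y)|^2+|\Gamma_e(y)|^2+\ell_0^2|\Xi(y)|^2\bigr)\lesssim\ell_0^3 .
\end{equation}
By \eqref{eq:avg}, the operators $\Psi S_b$, $\Gamma_eS_b$ and $\Xi S_b$ are therefore uniformly bounded for $b\ge\ell_0$. Outside a very rare set, the law of large numbers gives much more.

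\begin{lemma}[Faulty set]\label{lem:good}
There is a stationary set $\cF$, with dependence range $O(\ell)$ and $\PP(0\in\cF)\le e^{-\sqrt R}$, with the following property. Let $\Lambda$ be the set of points within distance $\ell$ of $\Z^3\setminus\cF$. For $b,b'\in\{\ell_1,\ell_2\}$,
\begin{gather}
\|\one_\Lambda S_b(\Psi^*\Psi-I)S_{b'}\|+\|\one_\Lambda S_b\Psi^*\Gamma_eS_{b'}\|\lesssim\theta,\label{eq:G1}\\
\|\one_\Lambda(\Psi-\Phi)S_b\|+\|\one_\Lambda\Gamma_eS_b\|\lesssim\delta,\qquad\|\one_\Lambda\Xi S_b\|\lesssim\theta/\ell_+,\label{eq:G2}\\
K_{n-4}\|\one_\Lambda\one_{U_{n-4}}\Psi S_{\ell_2}\|\lesssim\theta .\label{eq:G3}
\end{gather}
The implicit constants do not depend on $K$ or $C_2$.
\end{lemma}
\noindent The proof is in appendix~\ref{app}. Let $\cF^+$ be the $2\ell_+$-neighborhood of $\cF$, and set
\[
U^+=U_{n-4}\cup\cF^+,\qquad A=\Psi S_{\ell_2},\qquad u^\perp=u-AA^*u .
\]
The next result says that, away from the defects, a low-energy state is a slow modulation of $\Psi$.

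\begin{proposition}[Large-scale Poincar\'e inequality]\label{prop:poinc}
Almost surely, for all $u\in\ell^2$,
\begin{align}
\|u^\perp\|&\lesssim\ell_2\|Hu\|+\theta\|u\|+K_{n-4}\|\one_{U^+}u\|,\label{eq:P}\\
\|u\|&\le C_1\bigl(\ell_+\|Hu\|+\|S_{\ell_+}\Phi^*u\|+K_{n-4}\|\one_{U^+}u\|\bigr),\label{eq:Oplus}
\end{align}
where $C_1$ does not depend on $K$ or $C_2$. Moreover, with $g=(\Xi S_{\ell_2})^*u$ and $g_e=(\Gamma_eS_{\ell_2})^*u$,
\begin{equation}\label{eq:Deq}
\begin{gathered}
DA^*u=A^*Hu-g-\sum_e\nabla_e^*g_e,\\
\|g\|\lesssim\frac\theta{\ell_+}\|u\|+\|\one_\cF u\|,\qquad\|g_e\|\lesssim\|u^\perp\|+\theta\|u\|+\|\one_\cF u\| .
\end{gathered}
\end{equation}
\end{proposition}
\begin{proof}
In this proof, implicit constants do not depend on $K$ or $C_2$. In Steps 1--3 we assume that $u$ vanishes on $\cF$. The operators in Lemma~\ref{lem:good} have range $O(\ell_2)\ll\ell$, so that the factor $\one_\Lambda$ can then be omitted.

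\emph{Step 1: smoothness of the envelope.} For $b\in\{\ell_1,\ell_2\}$, let $c_b=S_b\Psi^*u$. The adjoint of \eqref{eq:twoscale} gives
\begin{equation}\label{eq:Dc}
Dc_b=S_b\Psi^*Hu-(\Xi S_b)^*u-\sum_e\nabla_e^*(\Gamma_eS_b)^*u .
\end{equation}
Writing $u=u^\perp+\Psi S_{\ell_2}A^*u$ and using \eqref{eq:G1}--\eqref{eq:G2}, we get
\begin{equation}\label{eq:gs}
\|(\Xi S_b)^*u\|\lesssim\frac\theta{\ell_+}\|u\|,\qquad\|(\Gamma_eS_b)^*u\|\lesssim\delta\|u^\perp\|+\theta\|u\| .
\end{equation}
Let $L\le\ell_+$. By \eqref{eq:ell}, on $\{|q|\le q_0\}$ the multiplier $(1-S_L)D^{-1}$ is $O(L)$, and $(1-S_L)D^{-1}\nabla_e^*$ is $O(1)$. The part of $c_b$ with $|q|>q_0$ has norm $O(\ell_1^{-8}\ell_0^{3/2}\|u\|)=O(\theta\|u\|)$, since $|\Psi|\lesssim\ell_0^{3/2}$ by \eqref{eq:det}. Hence
\begin{equation}\label{eq:smooth}
\|(1-S_L)c_b\|\lesssim L\|Hu\|+\theta\|u\|+\delta\|u^\perp\| .
\end{equation}

\emph{Step 2: the remainder.} We apply [O] at level $n-4$ to $u^\perp$, and bound the three terms on its right-hand side. By \eqref{eq:twoscale}, \eqref{eq:avg} and \eqref{eq:G2}, $\|HAA^*u\|\lesssim\|u\|/\ell_2$, so that
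\[
\ell_1\|Hu^\perp\|\lesssim\ell_1\|Hu\|+\theta\|u\| .
\]
Next, replacing $\Phi_{n-4}$ by $\Phi$ changes $\|S_{\ell_1}\Phi_{n-4}^*u^\perp\|$ by $O(\ell_1\gamma_{n-4}\|u^\perp\|)=O(\delta\|u^\perp\|)$, by Plancherel's theorem. Replacing $\Phi$ by $\Psi$ costs as much, by \eqref{eq:G2}. By \eqref{eq:G1}, $S_{\ell_1}\Psi^*u^\perp$ differs from $(1-S_{\ell_2}^2)c_{\ell_1}$ by $O(\theta\|u\|)$ in norm. With \eqref{eq:smooth}, this gives
\[
\|S_{\ell_1}\Phi_{n-4}^*u^\perp\|\lesssim\ell_2\|Hu\|+\theta\|u\|+\delta\|u^\perp\| .
\]
Finally, by \eqref{eq:G3}, $K_{n-4}\|\one_{U_{n-4}}u^\perp\|\le K_{n-4}\|\one_{U_{n-4}}u\|+O(\theta\|u\|)$. Since $K\delta$ is small, we can absorb the terms $\delta\|u^\perp\|$, and obtain
\begin{equation}\label{eq:perp}
\|u^\perp\|\lesssim K\bigl(\ell_2\|Hu\|+\theta\|u\|\bigr)+K_{n-4}\|\one_{U_{n-4}}u\| .
\end{equation}

\emph{Step 3: observability at the new scale.} We have $\|u\|\lesssim\|u^\perp\|+\|c_{\ell_2}\|$. By \eqref{eq:G2}, $\|S_{\ell_+}c_{\ell_2}\|\le\|S_{\ell_+}\Phi^*u\|+O(\delta\|u\|)$. The remaining part of $c_{\ell_2}$ is bounded by \eqref{eq:smooth} with $L=\ell_+$. Since $K\ell_2\le\ell_+$ and $K\theta+\delta$ is small, \eqref{eq:perp} yields \eqref{eq:Oplus} with a constant that does not depend on $K$.

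\emph{Step 4: general $u$.} Let $\chi=\min(1,\dist(\cdot,\cF)/\ell_+)$. Then $\chi u$ vanishes on $\cF$, and
\[
\|(1-\chi)u\|+\ell_+\|[H,\chi]u\|\lesssim\|\one_{\cF^+}u\| .
\]
Applying Steps 2 and 3 to $\chi u$ gives \eqref{eq:P} and \eqref{eq:Oplus}. The identity \eqref{eq:Dc} holds for all $u$. The bounds in \eqref{eq:Deq} follow from \eqref{eq:gs} applied to $u-\one_\cF u$.
\end{proof}
We now fix $K\ge2C_1+1$. By the averaging principle, \eqref{eq:P} and \eqref{eq:Deq} also hold for waves, in the norm $\av\cdot$.

\section{Closing the induction}\label{sec:close}

This section proves [C], [O] and [U] at level $n+1$, and thereby Proposition~\ref{prop:ind}.

\paragraph{Improvement of the correctors.} We first record that resolvent waves put little weight on the defects. Let $\eta=1/\ell_+$, and let $u$ be a linear combination, with bounded coefficients, of the waves $\eta(H\pm im\eta)^{-1}u_F$, $1\le m\le4$, where the wave $u_F$ is as in Lemma~\ref{lem:site}(iii). That lemma and [U](c) at level $n-4$ give
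\[
\av{\one_{U^+}u}^2\le C_F\Bigl(\ell_1^{-2.9/3}+\ell_+^6\bigl(\ell_1^{-20}+\PP(0\in\cF^+)\bigr)\Bigr).
\]
Since $\PP(0\in\cF^+)\lesssim\ell_+^3e^{-\sqrt R}$, and since $|u|\le C_F\ell_+^3$, we obtain
\begin{equation}\label{eq:ondef}
K_{n-4}\av{\one_{U^+}u}+\ell_+\av{\one_\cF u}\le C_F\,\ell^{-0.45}.
\end{equation}

\begin{lemma}[Correctors]\label{lem:C}
We have $\cE(k_{a,n+1},1/\ell_+)\lesssim R^{-3}\gamma_n^2$. In particular, \textup{[C]} holds at level $n+1$.
\end{lemma}
\begin{proof}
Let $k=k_{a,n+1}$, $\eta=1/\ell_+$ and $\cE=\cE(k,\eta)$. We introduce the waves
\[
r=Hf_\ell(H)\Phi^a,\qquad u_j=(H/\eta)^{j+1}\psi_\eta(H)\Phi^a\quad(j=0,1,2).
\]
By \eqref{eq:corr}, $\av r\lesssim\gamma_n$. By \eqref{eq:E}, $\av{u_j}\lesssim X:=\cE^{1/2}/\eta$. Set $\Theta=\theta X+\ell^{-0.45}$.

\emph{Step 1: reduction to the old residual.} We have
\[
\cE=\eta\tr\ip{u_0}r+\int E^2\psi_\eta\,(1-f_\ell)\,d\nu_k .
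\]
Where $1-f_\ell>\frac12$ we have $|E|\gtrsim1/\ell$, and there $\psi_\eta\lesssim R^{-8}\psi_{1/\ell}$. Hence
\begin{equation}\label{eq:E1}
\cE\lesssim\eta\,|\ip{u_0}r|+R^{-8}\gamma_n^2 .
\end{equation}

\emph{Step 2: the envelope of $u_0$ lives at low frequencies.} By partial fractions, \eqref{eq:ondef} applies to each $u_j$, with $F=\sI$. Since $Hu_j=\eta u_{j+1}$ and $\ell_2\eta\le\theta$, \eqref{eq:P} gives $\av{u_j^\perp}\lesssim\Theta$ for $j=0,1$. Let $\phi_j=A^*u_j$. By \eqref{eq:Deq}, for $j=0,1$,
\[
D\phi_j=\eta\,\phi_{j+1}-g-\sum_e\nabla_e^*g_e,\qquad\av g\lesssim\eta\Theta,\qquad\av{g_e}\lesssim\Theta .
\]
Let $Q_<$ and $Q$ be the Fourier projections on $\{|q|<\eta\}$ and on $\{\eta\le|q|\le q_0\}$. By \eqref{eq:ell}, $Q\phi_j=\eta D^{-1}Q\phi_{j+1}+O(\Theta)$. As before, the frequencies $|q|>q_0$ contribute $O(\theta X)$. Iterating once,
\begin{equation}\label{eq:phi0}
\phi_0=Q_<\phi_0+\eta^2D^{-2}Q\,\phi_2+O(\Theta),
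\end{equation}
where the error is measured in $\av\cdot$.

\emph{Step 3: the envelope of $r$ has little weight there.} Let $w=A^*r$, so that $\av w\lesssim\gamma_n$. Its $b$-th block is a wave with momentum $k-k_{b,n+1}$ and dependence range $O(\ell)$. The covariance of $w-\EE w$ is thus $O(\gamma_n^2)$ and supported in a ball of radius $O(\ell)$. So $w-\EE w$ has a spectral density bounded by $C\ell^3\gamma_n^2$. The mean of the $a$-th block is proportional to $\mu(k)$, which vanishes by Lemma~\ref{lem:nodes}. The means of the other blocks are plane waves with momenta bounded away from $0$. The spectral measure $\varrho$ of $w$ therefore satisfies
\[
\int(1+|q|/\eta)^{-4}\,d\varrho(q)\lesssim(\ell^3\eta^3+\eta^4)\,\gamma_n^2\lesssim R^{-3}\gamma_n^2 .
\]

\emph{Conclusion.} We have $\ip{u_0}r=\ip{\phi_0}w+\ip{u_0^\perp}r$. By \eqref{eq:phi0}, Step 3 and $\theta\le R^{-3/2}$, this is $O(\gamma_n(R^{-3/2}X+\ell^{-0.45}))$. Inserting it in \eqref{eq:E1} gives
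\[
\cE\lesssim R^{-3/2}\gamma_n\,\cE^{1/2}+\ell^{-0.2}\gamma_n^2+R^{-8}\gamma_n^2 ,
\]
and hence $\cE\lesssim R^{-3}\gamma_n^2$. This is smaller than $\gamma_{n+1}^2=R^{-5/2}\gamma_n^2$, since $R$ is large.
\end{proof}

\paragraph{Removal of non-resonant defects.} Inequality \eqref{eq:Oplus} has the form of [O], but the set $U^+$ is too dense for the new scale. We thin it out, keeping only the sites that are still resonant. The main point is that the Green's function is concentrated near a resonant site. This prevents many weak defects from combining into a low-energy state.

\begin{lemma}[Defects]\label{lem:U}
If $C_2$ is large enough, there is $U_{n+1}\subset U^+$ satisfying \textup{[O]} and \textup{[U]} at level $n+1$.
\end{lemma}
\begin{proof}
Let $L=\ell_+$, $\hat L=\hat L_{n+1}$, $\eta=1/L$, $G=(H-i\eta)^{-1}$ and $\rho_0=L^{1/20}$. Lemma~\ref{lem:count} in the appendix shows that
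\begin{equation}\label{eq:count}
\|\#(U^+\cap B(0,\rho))\|_{L^p(\PP)}\le K_{n+1}\rho^{2\kappa}\qquad(1\le\rho\le\hat L).
\end{equation}
Thus [U](b) holds for any subset of $U^+$.

\emph{Step 1: definition.} The Chebyshev coefficients of $(E-i\eta)^{-1}$ on $[-h,h]$ decay exponentially at a rate $c\eta$. So there is a polynomial $\tilde G$ in $H$, of range at most $\hat L/4$, with $\|\tilde G-G\|\le L^{-10}$. We call $x\in U^+$ \emph{crowded} if
\[
\#\bigl(U^+\cap B(x,2\rho_0)\bigr)>\rho_0^{3\kappa}\qquad\text{or}\qquad\#\bigl(U^+\cap B(x,\hat L/2)\bigr)>L^{3\kappa},
\]
and \emph{resonant} if
\begin{equation}\label{eq:res}
\eta^2\sum_y|\tilde G(x,y)|^2>\rho_0^{-4\kappa}\qquad\text{or}\qquad\eta^2\sum_{|y-x|>\rho_0}|\tilde G(x,y)|^2>L^{-4\kappa}.
\end{equation}
Let $U_{n+1}$ be the set of points of $U^+$ that are crowded or resonant. It is stationary and has dependence range $\hat L$.

\emph{Step 2: observability.} Let $U'=U^+\setminus U_{n+1}$. Split the kernel of $\one_{U'}\tilde G$ into the parts $|x-y|\le\rho_0$ and $|x-y|>\rho_0$, and apply the Cauchy--Schwarz inequality in each row. Since no point of $U'$ is crowded, a given $y$ occurs in at most $\rho_0^{3\kappa}$ rows of the first part, and in at most $L^{3\kappa}$ rows of the second. Since no point of $U'$ is resonant, we get
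\[
\eta\,\|\one_{U'}\tilde G\|\le\rho_0^{-\kappa/2}+L^{-\kappa/2}.
\]
Writing $u=G(H-i\eta)u$, we conclude that $\|\one_{U'}u\|\lesssim\rho_0^{-\kappa/2}(L\|Hu\|+\|u\|)$. The product $C_1K_{n-4}\rho_0^{-\kappa/2}$ is small, so the contribution of $U'$ to \eqref{eq:Oplus} can be absorbed. This proves [O], since $K\ge2C_1+1$, provided $C_2\ge2C_1$.

\emph{Step 3: sparsity at small scales.} Suppose $L<\lambda^{-100/\kappa}$. The set $U^+$ is contained in the union of the sets $\cF^+$ produced at the steps $0\le j\le n$. Hence
\[
\PP(0\in U^+)\lesssim\sum_{j\ge0}L_{j+1}^3\exp(-L_j^{\alpha/2}),
\]
which is at most $L^{-20}$ for $\lambda$ small. So [U](a) and (c) hold with $\cA_{n+1}=\emptyset$.

\emph{Step 4: sparsity at large scales.} Suppose $L\ge\lambda^{-100/\kappa}$, so that $\lambda^{-3}\le L^{0.03\kappa}$. By \eqref{eq:count} and Markov's inequality, the origin is crowded with probability at most $L^{-30}$, because $\rho_0^{-\kappa p}=L^{-50}$. Let
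\[
Y=\sum_y|G(0,y)|^2,\qquad Y_{\rm far}=\sum_{|y|>\rho_0}|G(0,y)|^2 .
\]
If the origin is resonant, then \eqref{eq:res} holds with $Y$ and $Y_{\rm far}$ in place of the two sums and with halved thresholds. The identity $\eta Y=\tr\operatorname{Im}G(0,0)$ gives $\eta Y\le2\|G(0,0)\|$. A resonant origin therefore implies the event
\[
\cA_{n+1}=\bigl\{\eta\|G(0,0)\|\ge\tfrac14L^{-4\kappa}\bigr\}.
\]
By Lemma~\ref{lem:site}(i), $\PP_0(\cA_{n+1})\le L^{-3+13\kappa}$. This proves [U](c). In the same way, the first event in \eqref{eq:res} has probability $O((\lambda L\rho_0^{-4\kappa})^{-3})=O(L^{-3+0.7\kappa})$.

To treat the second event, let $f=f_{c\rho_0}$ and consider the polynomial $(1-f(E)/f(i\eta))/(E-i\eta)$. For $c$ small, its value at $H$ has range at most $\rho_0$, so that subtracting it from $G$ does not change $Y_{\rm far}$. By \eqref{eq:f} and Lemma~\ref{lem:dos},
\[
\EE Y_{\rm far}\le\int\frac{f(E)^2}{E^2+\eta^2}\,d\cN(E)\lesssim\rho_0^{-1+2\kappa}.
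\]
By Markov's inequality and Lemma~\ref{lem:site}(ii), the second event has probability at most
\[
2L^{4\kappa}\eta^2\,\EE\bigl[Y_{\rm far}\one_{\cA_{n+1}}\bigr]\lesssim L^{4\kappa-2}\,L^{-1+5\kappa}\,\rho_0^{-1+2\kappa}\le L^{-3}.
\]
Adding the three probabilities gives [U](a).
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Existence.} By [C], the momenta $k_{a,n}$ converge to some $k_a$, with $|k_a-k_{a,n}|\lesssim\gamma_n$. Let $\Pi_a$ be the orthogonal projection on $\ker\sH(k_a)$. The bound \eqref{eq:mass} holds at $k=k_a$ for every $n$. Letting $n\to\infty$ gives $\|\Pi_a\sI-\sI\|\lesssim L_0^{-1/5}=\lambda^{1/10}$. By Lemma~\ref{lem:parity}, $\ip\sI{\Pi_a\sI}=Z_aI$ with $Z_a\in[\frac12,1]$. We set $\Omega_a=Z_a^{-1/2}\Pi_a\sI$. Then $H\Psi_a^\infty=0$, $\ip{\Omega_a}{\Omega_a}=I$, and $\Omega_a\to\sI$ as $\lambda\to0$. Since $\ell_0|k_a-k_{a,n+1}|\to0$, the amplitude of the approximate Bloch wave $\Psi^a$ of step $n$ converges to $\Omega_a$ in $L^2(\PP)$ as $n\to\infty$.

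\emph{The kernel.} Let $F\in L^2(\PP;\C^2)$ be bounded and depend on finitely many $v_x$, and let $u_F$ be the corresponding wave with momentum $k_a$. At step $n$, let $u=\psi_{1/\ell_+}(H)u_F$. Then $\av u\le\|F\|$ and $\av{Hu}\lesssim\|F\|/\ell_+$. By \eqref{eq:P} and \eqref{eq:ondef}, $\av{u^\perp}\to0$ as $n\to\infty$. Hence
\[
\|\Pi_aF\|^2=\lim_{n\to\infty}\ip u{u_F}\lesssim\|F\|\,\limsup_{n\to\infty}\av{S_{\ell_2}\Psi^*u_F}.
\]
The field $\Psi^*u_F$ has bounded second moments and dependence range $O(\ell_0)$. After smoothing, its fluctuation is therefore $O((\ell_0/\ell_2)^{3/2})$. The means of the blocks $b\ne a$ oscillate, and are suppressed by $S_{\ell_2}$. The modulus of the mean of the $a$-th block tends to $|\ip{\Omega_a}F|$. So $\|\Pi_aF\|^2\lesssim\|F\|\,|\ip{\Omega_a}F|$, with a constant independent of $F$. By density this holds for all $F\in L^2(\PP;\C^2)$. An element of the kernel that is orthogonal to the columns of $\Omega_a$ is thus zero. This proves (i).

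\emph{The Born formula.} Let $\Omega'=Z_a^{-1/2}\Omega_a$, which has mean $I$. Taking the expectation of $\sH(k_a)\Omega'=0$ gives
\[
d(k_a)\cdot\sigma+\lambda\ip{V(0)}{\Omega'}=0 .
\]
Let $\sH_0$ be the operator $\sH(k_a)$ without the term $\lambda V(0)$, and let $\xi_\eta=(\sH_0+i\eta)^{-1}V(0)$. The $V(x)$ are independent and centered, and $|d|^{-2}$ is integrable on $\T^3$. Hence $\xi_\eta$ converges in $L^2(\PP)$, as $\eta\to0$, to a limit $\xi$ with $\|\xi\|\lesssim1$ and $\ip\xi{V(0)}=-M$. Therefore
\[
\ip{V(0)}{\Omega'}=\lim_{\eta\to0}\ip{\xi_\eta}{(\sH_0-i\eta)\Omega'}=-\lambda\ip\xi{V(0)\Omega'}=\lambda M+o(\lambda).
\]
This proves (ii).

\emph{The density of states.} The upper bound in (iii) is Lemma~\ref{lem:dos}, now valid for all $n$. If $|k-k_a|\le c\eta$, then $\|\sH(k)\Omega_a\|\lesssim c\eta$. Since $\Omega_a$ is close to $\sI$, this gives $\nu_k([-\eta,\eta])\ge\frac12$ when $c$ is small. Integrating over $k$ gives the lower bound.

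All constants depend on $d$ only through its degree, a bound on its coefficients, the distances between its zeros, a bound on $(\nabla d)^{-1}$ at these zeros, and a lower bound on $|d(k)|/\dist(k,d^{-1}(0))$. These are uniform on $\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
Fix $q$, and let $\mathsf B=q\cdot\nabla\sH(k_a)$. The map $\mathcal C$ of Lemma~\ref{lem:parity} anticommutes with $\mathsf B$ and commutes with $\Pi_a$. So $D_a(q)$ is Hermitian and traceless, and it is linear in $q$. The limit of $J_a$ follows from $\Omega_a\to\sI$. By Theorem~\ref{thm:main}(i), $D_a(q)$ is the matrix of $\Pi_a\mathsf B\Pi_a$ in an orthonormal basis of $\ker\sH(k_a)$.

Let $\sH_\eps=\eps^{-1}\sH(k_a+\eps q)=\eps^{-1}\sH(k_a)+\mathsf B+O(\eps)$. If $F$ is in the range of $\sH(k_a)$, then $(\sH_\eps-z)^{-1}F=O(\eps)$. By density, $(\sH_\eps-z)^{-1}(1-\Pi_a)\to0$ strongly. If $F$ is in the kernel and $F'=(\Pi_a\mathsf B\Pi_a-z)^{-1}F$, then $(\sH_\eps-z)F'=F+(1-\Pi_a)\mathsf BF'+O(\eps)$, and so $(\sH_\eps-z)^{-1}F\to F'$. Therefore
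\[
(\sH_\eps-z)^{-1}\to(\Pi_a\mathsf B\Pi_a-z)^{-1}\Pi_a\qquad\text{strongly}.
\]
Testing with $\sI$ gives \eqref{eq:pole}. By the Stone--Weierstrass theorem, $g(\sH_\eps)\Omega_a\to\Omega_a\,g(D_a(q))$ for $g\in C_0(\R)$. Taking $g=1$ on the spectrum of $D_a(q)$ shows that no spectral mass escapes to infinity. The convergence thus extends to $g(E)=e^{-itE}$.

Suppose now that $\hat\phi$ is smooth and compactly supported. Then $I_\eps\phi$ is a superposition of waves with momenta $k_a+\eps q$ and amplitudes $\Omega_a\hat\phi(q)$. By stationarity and Plancherel's theorem, the expectation in \eqref{eq:dyn} equals, for $\eps$ small,
\[
\int_{\R^3}\bigl\|\bigl(e^{-it\sH_\eps}\Omega_a-\Omega_ae^{-itD_a(q)}\bigr)\hat\phi(q)\bigr\|^2\frac{dq}{(2\pi)^3}.
\]
It tends to $0$ by dominated convergence. The general case follows by density, since $\EE\|I_\eps\phi\|^2=\eps^3\sum_x|\phi(\eps x)|^2\to\|\phi\|^2$ for every Schwartz function $\phi$.
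\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
Let $\phi$ be smooth, normalized, and supported in the unit ball. The clean Weyl operator has absolutely continuous spectrum, and $J_a\to\nabla d(k_a^0)$. So there is $t_0>0$ such that, for all small $\lambda$, the norm of $e^{-it_0D_a}\phi$ outside the ball of radius $2$ is at least $\frac23$.

Let $\eps=t_0/t$ and $\phi_\eps(x)=\eps^{3/2}e^{ik_a\cdot x}\phi(\eps x)$. In $L^2(\PP;\ell^2)$, the difference $\phi_\eps-I_\eps\phi$ has norm $O(\|\Omega_a-\sI\|)$, which is small. Also $HI_\eps\phi=O(\eps)$, so that $\chi(H)I_\eps\phi-I_\eps\phi\to0$. Let $W=\chi(H)e^{-itH}$. By \eqref{eq:dyn}, the minimum principle below applies for $t$ large: the norm of $\one_{\{|x|>2/\eps\}}W\phi_\eps$ is at least $\frac12$. Since $\phi_\eps$ is supported in $\{|x|\le1/\eps\}$, the triangle inequality and stationarity give
\[
\tfrac14\le\|\phi_\eps\|_{\ell^1}^2\ \EE\sum_{|x|>1/\eps}|W(x,0)|^2 .
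\]
It remains to note that $\|\phi_\eps\|_{\ell^1}^2\lesssim\eps^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hall}]
The upper bound of Theorem~\ref{thm:main}(iii) holds uniformly on $\mathcal D\times[0,\lambda_0]$, the case $\lambda=0$ being elementary. Let $\|B\|_2^2=\cT(B^*B)$. Left and right multiplication by $H$ are commuting self-adjoint operators for this norm. For smooth $g$, the operator $\partial_jg(H)$ is obtained by applying the divided difference of $g$, evaluated at this pair, to the bounded operator $\partial_jH$. If $g$ is supported in $[-\eta,\eta]$, its divided difference vanishes unless one argument lies in this interval. Hence
\[
\|\partial_jg(H)\|_2\lesssim\|g'\|_\infty\,\cN([-\eta,\eta])^{1/2}.
\]
Let $P_\eta=\vartheta(H/\eta)$, where $\vartheta$ is smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Then $\|\partial_j(P_\eta-P_{\eta/2})\|_2\lesssim\eta^{1/2-\kappa}$, and $\|P_\eta-P\|_2\to0$. Summing over dyadic scales gives $\|\partial_jP\|_2\lesssim1$ and $\|\partial_j(P-P_\eta)\|_2\lesssim\eta^{1/2-\kappa}$. Moreover $\|\partial_jP_\eta\|\lesssim\eta^{-1}$, and $P-P_\eta$ is a bounded function of $H$ supported in $[-\eta,\eta]$. Consequently
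\[
\bigl|\cT(P[\partial_iP,\partial_jP])-\cT(P_\eta[\partial_iP_\eta,\partial_jP_\eta])\bigr|\lesssim\eta^{1/2-\kappa}+\eta^{-2}\cN([-\eta,\eta])\lesssim\eta^{1/2-\kappa}.
\]
For fixed $\eta$, both $P_\eta$ and $\partial_jP_\eta$ are norm continuous in $(d,\lambda)$. Thus $\Ch_{ij}$ is a uniform limit of continuous functions.
\end{proof}

\appendix
\section{Probabilistic estimates}\label{app}

We use the notation of step $n$ in section~\ref{sec:poincare}. If a field has dependence range $O(b)$, its sums over cubes of side $b$ split into $O(1)$ families of independent variables. Concentration inequalities are applied to each family separately. Besides the inequalities of Hoeffding and Rosenthal \cite{BLM13}, we use the following form of Chernoff's bound. If $m$ independent variables take values in $[0,B]$ and have means at most $\beta/2$, then their average exceeds $\beta$ with probability at most $e^{-cm\beta/B}$.

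\begin{proof}[Proof of Lemma~\ref{lem:good}]
We attach a list of tests to each site $x$, and let $\cF$ be the set of points within distance $3\ell$ of a site where a test fails. Each test fails with probability at most $\ell^Ce^{-cR}$. Since $R=\ell^\alpha$, this gives $\PP(0\in\cF)\le e^{-\sqrt R}$ for $\lambda$ small. The tests involve only moduli of $2\times2$ blocks, so that $\cF$ is stationary, and they have dependence range $O(\ell)$.

\emph{The bound \eqref{eq:G1}.} Let $\xi$ be a $2\times2$ block of $\Psi^*\Psi$ or of $\Psi^*\Gamma_e$. We test whether
\[
\bigl|\bigl(S_b(\xi-\EE\xi)S_{b'}\bigr)(x,y)\bigr|\le\theta\max(b,b')^{-3}\qquad\text{for all }y .
\]
This kernel is a sum over $O((\min(b,b')/\ell_0)^3)$ cubes of side $\ell_0$. By \eqref{eq:det}, each term is $O(\ell_0^3b^{-3}b'^{-3})$. By Hoeffding's inequality, the bound fails at a given $y$ with probability at most $C\exp(-c\theta^2(\ell_1/\ell_0)^3)$, and $\theta^2(\ell_1/\ell_0)^3\ge R$. The kernel vanishes unless $|x-y|\lesssim\max(b,b')$. By Schur's test, $\|\one_\Lambda S_b(\xi-\EE\xi)S_{b'}\|\lesssim\theta$.

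On the diagonal blocks, $\EE\xi$ equals $I$ for $\Psi^*\Psi$ and $0$ for $\Psi^*\Gamma_e$. On the other blocks, it is a bounded matrix times a plane wave whose momentum is bounded away from $0$. In that case $\|S_b(\EE\xi)S_{b'}\|\lesssim\ell_1^{-8}\le\theta$.

\emph{The bounds \eqref{eq:G2} and \eqref{eq:G3}.} By \eqref{eq:avg}, it suffices to test whether the average over $B(x,Cb)$ of a nonnegative field is at most a threshold $\beta$. We apply Chernoff's bound to averages over cubes, which are bounded thanks to \eqref{eq:det}. In each case the mean is much smaller than $\beta$.
\begin{itemize}[leftmargin=*,itemsep=2pt]
\item For $|\Psi-\Phi|^2+|\Gamma_e|^2$, we use cubes of side $\ell_0$, with $B\lesssim1$ and $\beta=\delta^2$. The mean is $O(L_0^{-2/5})$ by \eqref{eq:means}, and $m\beta/B\gtrsim\delta^2(\ell_1/\ell_0)^3\ge\ell^{1/10}$.
\item For $|\Xi|^2$, we use cubes of side $\ell_0$, with $B\lesssim\ell_0^{-2}$ and $\beta=(\theta/\ell_+)^2$. The mean is $O(\ell^{-2.2})$, and $m\beta/B\gtrsim\theta^2\ell_1^3/(\ell_0\ell_+^2)\ge\ell^{1/20}$.
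\item For $\one_{U_{n-4}}|\Psi|^2$ and $b=\ell_2$, we use cubes of side $\hat L_{n-4}$, with $B\lesssim1$ and $\beta=(\theta/K_{n-4})^2$. By [U](a), the mean is $O(\ell_0^3\ell_1^{-3+\kappa})=O(\ell^{-1/4})$. Moreover $m\beta/B\gtrsim\theta^{-1}K_{n-4}^{-2}\log^{-6}\ell\ge R$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}[Counting defects]\label{lem:count}
If $C_2$ is large enough, depending on $p$, then \eqref{eq:count} holds.
\end{lemma}
\begin{proof}
The set $\cF^+$ contributes at most $C\hat L_{n+1}^3\,\PP(0\in\cF^+)^{1/p}\le1$. For $\rho\le\hat L_{n-4}$, the set $U_{n-4}$ contributes at most $K_{n-4}\rho^{2\kappa}$, by [U](b). For larger $\rho$, cover $B(0,\rho)$ by $O((\rho/\hat L_{n-4})^3)$ cubes of diameter $\hat L_{n-4}$. Rosenthal's inequality for nonnegative variables, with [U](a) and (b), gives
\[
\|\#(U_{n-4}\cap B(0,\rho))\|_{L^p(\PP)}\le C_p\Bigl(\rho^3\ell_1^{-3+\kappa}+(\rho/\hat L_{n-4})^{3/p}K_{n-4}\hat L_{n-4}^{2\kappa}\Bigr).
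\]
Since $(\hat L_{n+1}/\ell_1)^3\le\ell^{16\alpha}\le\ell_1^\kappa$ and $3/p\le2\kappa$, the right-hand side is at most $2C_pK_{n-4}\rho^{2\kappa}$. We conclude with $K_{n+1}\ge C_2K_{n-4}$.
\end{proof}

\end{document}
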